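\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PSL}{PSL(2,\mathbf R)}

\begin{document}
\title{Liouville thickenings of closed manifolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Closed manifolds $M$ such that $M\times[0,1]$ is a Liouville domain, with both
boundary components convex, are considered. In every odd dimension at least
five, infinitely many simply connected ones are constructed, and every finitely
presented group is realized as the fundamental group of one. As the main step,
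every bundle of closed oriented surfaces of sufficiently large genus over a
Liouville domain is shown to be a Liouville domain.
\end{abstract}

\section{Introduction}

This paper concerns the topology of exact symplectic manifolds with
disconnected convex boundary. We say that a closed manifold $M$ of dimension
$2n-1$ \emph{has a Liouville thickening} if $M\times[0,1]$ is a Liouville domain
(cf.\ definition \ref{defn::thick}). For $n\geq2$ such a domain is very far from
being Stein: it has homology in degree $2n-1$, whereas a Stein domain has none
above degree $n$. The problem of describing the manifolds $M$ that occur goes
back to the first examples, found by McDuff \cite{McDuff} and Geiges
\cite{Geiges94,Geiges95}.

In dimension three many examples are available. They include the unit tangent
bundles of hyperbolic surfaces \cite{McDuff}, manifolds with oriented Anosov
flows, by work of Mitsumatsu \cite{Mitsumatsu}, and manifolds with cooriented
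foliations having no invariant transverse measure \cite{Massoni}. There are also
restrictions on the fundamental group. In particular, $S^3$ has no Liouville
thickening, for its only tight contact structure is the standard one
\cite{Eliashberg92}, and this is not a component of a disconnected convex
boundary \cite{McDuff}.

Much less is known in higher dimensions. Examples were given by Geiges in
dimension five \cite{Geiges94}, and by Massot, Niederkr\"uger and Wendl in all
odd dimensions \cite{MNW}. They are $T^n$-bundles over $T^{n-1}$ associated with
totally real number fields. To the best of our knowledge, it has remained open
whether a simply connected manifold, or even one with $b_1=0$, can have a
Liouville thickening when $n\geq3$.

Attaching Weinstein handles to the known examples, as done for other purposes
by Bowden, Crowley and Stipsicz \cite{BCS}, does not answer this question. It can
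make the domain simply connected. However, handles of index at most $n$ do not
change the non-zero homology in degree $2n-2$, so the result is never the
product of an interval with a simply connected manifold. We prove that the
fundamental group is in fact subject to no restriction (cf.\ subsections
\ref{subsec::sc} and \ref{subsec::groups}).

\begin{thm}\label{thm::main}
Let $n\geq3$.
\begin{enumerate}
\item There are infinitely many homotopy types of closed simply connected
$(2n-1)$-manifolds having a Liouville thickening.
\item Every finitely presented group is the fundamental group of a closed
$(2n-1)$-manifold having a Liouville thickening.
\end{enumerate}
\end{thm}

By the discussion above, the bound $n\geq3$ is sharp. The symplectic input is a
way of raising the dimension of a Liouville domain without changing the number
of its boundary components (cf.\ section \ref{sec::bundles}).

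\begin{thm}\label{thm::bundles}
For every Liouville domain $W$ there is an integer $g_0$ with the following
property. If $E\to W$ is a smooth bundle of closed connected oriented surfaces of
genus at least $g_0$, then $E$ admits the structure of a Liouville domain.
\end{thm}

Thurston's construction \cite{Thurston} gives a symplectic form on $E$ for which
the fibers are symplectic, and such a form is never exact. Here the fibers have
zero area, and non-degeneracy along them comes from Poisson brackets of
functions on the base. The first order term of our Liouville form has the shape
used by Bourgeois for contact forms on products with a two-torus
\cite{Bourgeois}. We use many pairs of functions instead of one, so that only the
sum of their brackets needs to be positive. A second order term then spreads
this sum evenly over each fiber.

Theorem \ref{thm::bundles} will be applied to McDuff's homogeneous domain on the
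quotient of $\PSL$ by the $(2,3,7)$ triangle group, taking suitable Hurwitz
surfaces as fibers. This gives locally homogeneous examples with vanishing first
homology in all odd dimensions. A plus construction by Weinstein handles then
makes them simply connected and preserves the product structure.

We do not claim that the resulting Liouville forms have the special shape
$e^t\alpha_++e^{-t}\alpha_-$ required of a Liouville pair in \cite{MNW}. Nor do
we decide whether spheres of dimension at least five have Liouville thickenings.

\bigskip

Section \ref{sec::thick} collects the results we quote and adapts the plus
construction to Liouville thickenings. Theorem \ref{thm::bundles} is proved in
section \ref{sec::bundles}. The examples are built in section
\ref{sec::applications}.

\section{Liouville thickenings}\label{sec::thick}

Manifolds are smooth and, except for boundaries, connected. Homology has integer
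coefficients unless otherwise stated.

A Liouville domain is a compact manifold $W$ of dimension $2m>0$ with a one-form
$\lambda$ such that $\omega=d\lambda$ is symplectic and the vector field $Z$
defined by $\iota_Z\omega=\lambda$ points outwards along $\partial W$. Its
completion is $\hat W=W\cup([0,\infty)\times\partial W)$. On the end one sets
$\lambda=e^s\lambda|_{\partial W}$, so that $Z=\partial_s$ there.

\begin{defn}\label{defn::thick}
A closed manifold $M$ \emph{has a Liouville thickening} if $M\times[0,1]$ admits
the structure of a Liouville domain.
\end{defn}

For three-dimensional homology spheres, known results combine into the following
criterion. It is needed only for the second part of theorem \ref{thm::main}.

\begin{prop}\label{prop::graph}
An irreducible graph manifold $Y$ which is an integral homology three-sphere with
infinite fundamental group has a Liouville thickening.
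\end{prop}
\begin{proof}
By a theorem of Boileau and Boyer \cite{BB}, such a $Y$ carries a cooriented taut
foliation. By Eliashberg and Thurston \cite{ET}, there is then a symplectic form
$\omega$ on $W=Y\times[0,1]$ which weakly fills a contact structure on each
boundary component (see \cite{Bowden,KR} for foliations of low regularity). A weak
filling which is exact near its boundary becomes a strong one after adding a
collar \cite[Proposition 4.1]{Eliashberg04}. This applies since $H^2(Y;\R)=0$.
Finally $H^2(W,\partial W;\R)\simeq H^1(Y;\R)=0$, so the Liouville form defined
near $\partial W$ extends to a primitive of $\omega$.
\end{proof}

We also need Eliashberg's existence theorem for Weinstein cobordisms
\cite{Eliashberg90}, \cite[Theorem 13.1]{CE}, in the following form.

\begin{thm}\label{thm::eliashberg}
Let $X$ be a compact manifold of dimension $2n\geq6$ obtained from a Liouville
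domain $(W,\lambda)$ by attaching a collar and handles of index at most $n$. If
$d\lambda$ extends to a non-degenerate two-form on $X$, then $\lambda$ extends to
a one-form making $X$ a Liouville domain.
\end{thm}

The cobordism $V$ in the next proof is the manifold version of the plus
construction of Kervaire and Quillen \cite{Kervaire,GT}. We recall how it is made,
since the indices of its handles matter.

\begin{prop}\label{prop::plus}
Let $N$ be a closed manifold of dimension $2n-1\geq5$ having a Liouville
thickening. Let $\pi_1N\to G$ be a surjection with perfect kernel onto a finitely
presented group. Then there is a closed $(2n-1)$-manifold $M$ having a Liouville
thickening, with $\pi_1M\simeq G$ and $H_*(M)\simeq H_*(N)$.
\end{prop}
\begin{proof}
Note that $N$ is orientable. Let $\tilde N$ be its covering with group $G$, so
that $H_1(\tilde N)=0$. As $G$ is finitely presented, the kernel is normally
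generated by finitely many disjoint embedded loops $\gamma_1,\dots,\gamma_r$.
Attach two-handles to $N\times[0,1]$ along the loops $\gamma_i\times\{1\}$. Call
$V'$ the resulting cobordism and $N'$ its upper boundary. Then $\pi_1V'=G$.

A lift of $\gamma_i$ bounds a singular oriented surface in $\tilde N$. Together
with a lift of the core of the $i$-th handle, this surface defines a class
$z_i\in H_2(\tilde V')=\pi_2V'$. Changing the framing of that handle changes the
value of $w_2$ on $z_i$, and the other framings do not affect it. We choose the
framings so that all these values vanish.

Read from the top, $V'$ has handles of index $2n-2\geq4$. Hence $N'\to V'$ induces
isomorphisms on $\pi_1$ and $\pi_2$. Since $\dim N'\geq5$, the classes $z_i$ are
represented by disjoint embedded spheres in $N'$. Their normal bundles have rank
at least three and vanishing $w_2$, so they are trivial. Attach three-handles
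along these spheres. Call $V$ the resulting cobordism and $M$ its upper boundary.

One has $\pi_1V=G$, and the based chain complex of $(\tilde V,\tilde N)$ is
\begin{equation}\label{eq::complex}
0\longrightarrow\Z[G]^r\xrightarrow{\ \mathrm{id}\ }\Z[G]^r\longrightarrow0,
\end{equation}
in degrees three and two. Read from the top, $V$ has handles of index $2n-3\geq3$
and $2n-2$, and the chain complex of $(\tilde V,\tilde M)$ is dual to
\eqref{eq::complex}. Therefore $\pi_1M=G$ and $M\to V$ is a simple homotopy
equivalence. Moreover $H_*(M)\simeq H_*(V)\simeq H_*(N)$.

Now let $W=N\times[0,1]$ be the given Liouville domain, and glue a copy of $V$
along $N$ to each boundary component:
\begin{equation}
X=V_-\cup W\cup V_+.
\end{equation}
The manifold $X$ is orientable and $H_*(X,W)=0$. Non-degenerate two-forms
inducing a given orientation are the sections of a bundle with connected
structure group, whose fiber is homotopy equivalent to the simply connected space
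$SO(2n)/U(n)$. The obstructions to extending $d\lambda$ from $W$ to $X$ thus lie
in cohomology groups of $(X,W)$ with constant coefficients, and these groups
vanish. Since $3\leq n$, theorem \ref{thm::eliashberg} makes $X$ a Liouville
domain.

By van Kampen's theorem, both inclusions $V_\pm\to X$ induce isomorphisms on
$\pi_1$. Their relative chain complexes are again \eqref{eq::complex}, so they are
simple homotopy equivalences. It follows that $X$ is an $s$-cobordism of dimension
at least six between two copies of $M$. By the $s$-cobordism theorem
\cite{Milnor66}, $X$ is diffeomorphic to $M\times[0,1]$.
\end{proof}

\section{Surface bundles over Liouville domains}\label{sec::bundles}

\subsection{General setup}

Fix a Liouville domain $(W,\lambda)$ of dimension $2m$. Any bundle $\pi:E\to W$ of
closed oriented surfaces extends to a bundle $\pi:\hat E\to\hat W$, where
$\hat E=E\cup([0,\infty)\times\partial E)$ and $\pi$ is a product map on the end.
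Pull-backs by $\pi$ will be omitted from the notation.

We say that a function or a form $\beta$, on $\hat W$ or on $\hat E$, has
\emph{weight} $k$ if $L_{\partial_s}\beta=k\beta$ for all sufficiently large $s$.
Weights add under wedge products and are preserved by $d$. The form $\lambda$ has
weight one, compactly supported forms have every weight, and functions of weight
zero are bounded. The Poisson bracket on $\hat W$ is defined by
\begin{equation}
\{f,h\}\,\omega^m=m\,df\wedge dh\wedge\omega^{m-1}.
\end{equation}
It has weight one whenever $f$ and $h$ do.

\begin{lem}\label{lem::criterion}
Let $\Lambda$ be a one-form of weight one on $\hat E$ such that $d\Lambda$ is
symplectic and $\Lambda(\partial_s)=0$ for large $s$. Then $E$ admits the
structure of a Liouville domain.
\end{lem}
\begin{proof}
Cartan's formula gives $\iota_{\partial_s}d\Lambda=\Lambda$ for large $s$. Hence
$E\cup([0,R]\times\partial E)$ is a Liouville domain for large $R$, and it is
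diffeomorphic to $E$.
\end{proof}

\subsection{Sums of Poisson brackets}

By a \emph{chart} we mean either a relatively compact coordinate ball in
$\hat W$, or a set $(0,\infty)\times B$ with $B$ a coordinate ball in
$\partial W$.

\begin{lem}\label{lem::brackets}
There are finitely many charts $U_1,\dots,U_r$, not necessarily distinct, and
functions $f_j,h_j$ of weight one on $\hat W$ with supports in $U_j$, such that
\begin{equation}
P=\sum_{j=1}^r\{f_j,h_j\}
\end{equation}
is positive everywhere.
\end{lem}
\begin{proof}
Let $\varrho$ be a smooth positive function which is constant on $W$, is a
non-decreasing function of $s$ on the end, and equals $e^s$ for $s\geq1$. We first
write the one-form $\varrho\lambda$, which has weight two, as
\begin{equation}\label{eq::decomposition}
\varrho\lambda=\sum_{j=1}^r f_j\,dh_j.
\end{equation}
Cover $\hat W$ by finitely many charts and take a subordinate partition of unity
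of weight zero. It is then enough to treat a one-form $\beta$ of weight two
supported in one chart.

On a relatively compact chart, choose any coordinates $x_i$. On
$(0,\infty)\times B$, choose $x_0=e^s$ and $x_i=e^sy_i$, where the $y_i$ are
coordinates on $B$. In both cases $\beta=\sum f_i\,dx_i$, where the $f_i$ have
weight one and vanish outside $\supp\beta$. Let $\chi$ be a function of weight
zero, supported in the chart and equal to one near $\supp\beta$. The functions
$h_i=\chi x_i$ have weight one and $\beta=\sum f_i\,dh_i$. This proves
\eqref{eq::decomposition}.

Differentiating \eqref{eq::decomposition} and using
$m\,\lambda\wedge\omega^{m-1}=\iota_Z\omega^m$ gives
\begin{equation}
P\,\omega^m=m\,(d\varrho\wedge\lambda+\varrho\,\omega)\wedge\omega^{m-1}
=(Z\varrho+m\varrho)\,\omega^m.
\end{equation}
As $Z\varrho\geq0$ and $\varrho>0$, the function $P$ is positive.
\end{proof}

Fix such data and let $A_j=\supp f_j\cup\supp h_j$. Each set $A_i\cap A_j$ is the
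union of a compact set and of rays in the direction $\partial_s$ issuing from it.
Hence it meets only finitely many connected components of $U_i\cap U_j$. Let
$\kappa$ be the total number of these components as $i<j$ vary, and set
\begin{equation}
g_0=2\kappa+1.
\end{equation}
This number does not depend on the bundle. From now on the fibers
$E_x=\pi^{-1}(x)$ have genus $g\geq g_0$.

\begin{lem}\label{lem::forms}
There are closed one-forms $a_j,b_j$ on $\pi^{-1}(U_j)$ with the following
properties.
\begin{enumerate}
\item One has $\int_{E_x}b_j\wedge a_j=1$ for all $x\in U_j$.
\item If $i\neq j$ and $x\in A_i\cap A_j$, then the wedge product of either of
$a_i,b_i$ with either of $a_j,b_j$ has zero integral over $E_x$.
\item If $U_j=(0,\infty)\times B$, then $a_j$ and $b_j$ are pulled back from
$E|_B$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $U_j$ is contractible, $\mathcal H_j=H^1(\pi^{-1}(U_j);\R)$ has dimension
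$2g$. Integrating wedge products over a fiber defines a symplectic form on it.

Suppose that $a_i,b_i$ have been chosen for all $i<j$. The integral of a closed
two-form over $E_x$ is locally constant in $x$. Therefore the second property
imposes at most $2\kappa$ linear conditions on a class in $\mathcal H_j$. These
conditions define a subspace of dimension at least $2g-2\kappa>g$, which cannot be
isotropic. So it contains two classes satisfying the first property. Any closed
representatives will do, and they can be chosen as in the third property.
\end{proof}

\subsection{The Liouville form}

Extending each summand by zero, define a one-form on $\hat E$ by
\begin{equation}
u=\sum_{j=1}^r(f_ja_j+h_jb_j).
\end{equation}
It has weight one and $u(\partial_s)=0$ for large $s$. For brevity, write it as
$u=\sum_{k=1}^{2r}\varphi_kc_k$, where $\varphi_k$ runs over the functions
$f_j,h_j$ and $c_k$ over the corresponding closed forms. Then
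$du=\sum d\varphi_k\wedge c_k$. Since $\omega^m$ has top degree on the base, one
finds
\begin{equation}\label{eq::du}
\omega^m\wedge du=0,\qquad
\frac m2\,\omega^{m-1}\wedge du\wedge du=\omega^m\wedge q,
\end{equation}
where $q$ is the two-form of weight one given by
\begin{equation}
q=\frac12\sum_{k,l=1}^{2r}\{\varphi_k,\varphi_l\}\,c_l\wedge c_k.
\end{equation}
The bracket of one of $f_i,h_i$ with one of $f_j,h_j$ vanishes outside
$A_i\cap A_j$. Hence lemma \ref{lem::forms} yields
\begin{equation}\label{eq::mean}
\int_{E_x}q=\sum_{j=1}^r\{f_j,h_j\}(x)=P(x)>0.
\end{equation}

The form $q$ need not be pointwise positive on the fibers, and we now correct
this. Choose a Riemannian metric on $\hat E$ which is a product on the end. Let
$\nu$ be the area form of the fibers, normalized to have integral one on each of
them, and extended by zero on their orthogonal complement. By \eqref{eq::mean},
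the restriction of $P\nu-q$ to each fiber is exact. Let $v$ be its unique co-exact
primitive on each fiber, again extended by zero on the orthogonal complement.

The one-form $v$ is smooth, because the Green operators of the fibers depend
smoothly on the base point. It has weight one by uniqueness, and
$v(\partial_s)=0$. The wedge product of $\omega^m$ with a two-form depends only on
the restriction of that form to the fibers, whence
\begin{equation}\label{eq::dv}
\omega^m\wedge(dv+q)=P\,\omega^m\wedge\nu.
\end{equation}

\begin{proof}[Proof of theorem \ref{thm::bundles}]
For $\varepsilon>0$ let
\begin{equation}
\Lambda=\lambda+\varepsilon u+\varepsilon^2v.
\end{equation}
This form has weight one and vanishes on $\partial_s$ for large $s$. Expand
$(d\Lambda)^{m+1}$ in powers of $\varepsilon$. The constant term is
$\omega^{m+1}=0$, and the linear term vanishes by \eqref{eq::du}. By
\eqref{eq::du} and \eqref{eq::dv}, the coefficient of $\varepsilon^2$ is
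\begin{equation}
(m+1)\,\omega^m\wedge dv+\binom{m+1}{2}\omega^{m-1}\wedge du\wedge du
=(m+1)\,P\,\omega^m\wedge\nu.
\end{equation}
This is a volume form. Therefore
\begin{equation}
(d\Lambda)^{m+1}=(m+1)\,\varepsilon^2
\Big(1+\sum_{k=1}^{2m}\varepsilon^kF_k\Big)P\,\omega^m\wedge\nu
\end{equation}
for some functions $F_k$ independent of $\varepsilon$. Every coefficient of the
expansion has weight $m+1$, so the $F_k$ have weight zero and are bounded. Thus
$d\Lambda$ is symplectic on the whole of $\hat E$ for small $\varepsilon$, and
lemma \ref{lem::criterion} applies.
\end{proof}

Taking $W=N\times[0,1]$ gives the following.

\begin{cor}\label{cor::bundles}
If $N$ has a Liouville thickening, then so does the total space of every bundle
over $N$ of closed oriented surfaces of sufficiently large genus.
\end{cor}

\section{Applications}\label{sec::applications}

In view of proposition \ref{prop::plus}, we look for iterated surface bundles
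whose fundamental group maps onto a given group with perfect kernel. If a group
$\Gamma$ acts on an abelian group $H$, we write $H_\Gamma$ for the group of
coinvariants.

\subsection{Quotients by the triangle group}\label{subsec::triangle}

We begin by recalling McDuff's example, in the homogeneous form due to Geiges and
Mitsumatsu \cite{McDuff,Geiges95,Mitsumatsu}. The group $\PSL$ has a left-invariant
coframe satisfying
\begin{equation}
d\theta_0=\theta_1\wedge\theta_2,\qquad d\theta_1=\theta_0\wedge\theta_2,\qquad
d\theta_2=\theta_1\wedge\theta_0.
\end{equation}
The curve $e^t\theta_0+e^{-t}\theta_1$ in $\mathfrak{sl}(2,\R)^*$ crosses the
co-adjoint orbits transversally, passing from the hyperbolic to the elliptic
ones. Regard it as a one-form $\lambda$ on $\PSL\times[-1,1]$. Then
\begin{equation}
(d\lambda)^2=4\cosh(2t)\,dt\wedge\theta_0\wedge\theta_1\wedge\theta_2,\qquad
dt(Z)=\tanh(2t).
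\end{equation}
Hence the quotient of $\PSL$ by any co-compact lattice has a Liouville
thickening.

Let $\Delta\subset\PSL$ be the $(2,3,7)$ triangle group, and set
\begin{equation}
Y=\Delta\backslash\PSL,\qquad \Pi=\pi_1Y.
\end{equation}
The manifold $Y$ is the Brieskorn homology sphere of type $(2,3,7)$
\cite{Milnor75}. It is Seifert fibered over the sphere with three exceptional
fibers. The group $\Pi$ is a central extension of $\Delta$ by the cyclic group
generated by the class $\zeta$ of a regular fiber. Both $\Pi$ and $\Delta$ are
perfect.

Let $\mathbf H$ be the hyperbolic plane. If $K\subset\Delta$ is a torsion-free
normal subgroup of finite index, then $\Delta$ acts on the closed surface
$\Sigma=K\backslash\mathbf H$, whose genus is $1+[\Delta:K]/84$. We call such a
Hurwitz surface \emph{admissible} if $H_1(\Sigma)_\Delta=0$.

\begin{lem}\label{lem::hurwitz}
There are admissible surfaces of arbitrarily large genus.
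\end{lem}
\begin{proof}
The group $\Delta$ is infinite, residually finite and virtually torsion-free. So
it has torsion-free normal subgroups $K_0$ of arbitrarily large finite index. Let
$\Sigma_0=K_0\backslash\mathbf H$ and $K=[K_0,\Delta]$. The group
$K_0/K=H_1(\Sigma_0)_\Delta$ is finitely generated and abelian. Its rank is the
first Betti number of $\Delta\backslash\Sigma_0$, which is a sphere. Hence $K$ is
again a torsion-free normal subgroup of finite index.

Since $\Delta$ is perfect, the three subgroups lemma gives
\begin{equation}
K=[K_0,[\Delta,\Delta]]\subset[[K_0,\Delta],\Delta]=[K,\Delta].
\end{equation}
Therefore $H_1(K\backslash\mathbf H)_\Delta=K/[K,\Delta]=0$.
\end{proof}

Admissible surfaces allow one to raise the dimension by two.

\begin{lem}\label{lem::step}
Let $N$ have a Liouville thickening, and let $\pi_1N\to G$ be a surjection with
perfect kernel $L$. Assume that a homomorphism $\delta:\pi_1N\to\Delta$ satisfies
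$\delta(L)=\Delta$. Let $N'\to N$ be the flat bundle with monodromy $\delta$ whose
fiber $\Sigma$ is an admissible surface of sufficiently large genus. Then $N'$,
with the induced homomorphisms to $G$ and $\Delta$, satisfies the same
hypotheses.
\end{lem}
\begin{proof}
By corollary \ref{cor::bundles}, $N'$ has a Liouville thickening. The map
$\pi_1N'\to\pi_1N$ is onto. So the kernel $L'$ of $\pi_1N'\to G$ maps onto $L$, and
hence onto $\Delta$. The covering of $N'$ associated with $L'$ is a $\Sigma$-bundle
over the covering of $N$ associated with $L$. This gives an exact sequence
\begin{equation}
H_1(\Sigma)_L\longrightarrow H_1(L')\longrightarrow H_1(L)\longrightarrow0.
\end{equation}
Here $H_1(\Sigma)_L=H_1(\Sigma)_\Delta=0$ and $H_1(L)=0$. Thus $L'$ is perfect.
\end{proof}

\subsection{Simply connected examples}\label{subsec::sc}

The manifold $Y$ satisfies the hypotheses of lemma \ref{lem::step}, with $G$
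trivial and $\delta$ the projection $\Pi\to\Delta$. Applying the lemma $n-2$ times
gives admissible surfaces $\Sigma_i=K_i\backslash\mathbf H$ such that
\begin{equation}
N=\Delta\backslash\big(\PSL\times\Sigma_1\times\dots\times\Sigma_{n-2}\big)
\end{equation}
has a Liouville thickening and $H_1(N)=0$. By proposition \ref{prop::plus}, there
is a closed simply connected $(2n-1)$-manifold $M$ with the homology of $N$ which
has a Liouville thickening.

It remains to distinguish infinitely many of these manifolds. The genus $g$ of
$\Sigma_1$ can be taken arbitrarily large. Let $K=\bigcap K_i$ and
$H=H^1(\Sigma_1;\R)$. The manifold $N$ is the quotient of
$(K\backslash\PSL)\times\prod\Sigma_i$ by a free action of $\Delta/K$. The
projection $K\backslash\PSL\to\Sigma_1$ is equivariant. It is injective on first
real cohomology, since its image on fundamental groups has finite index. By the
K\"unneth formula, $H^2(N;\R)$ therefore contains $(H\otimes H)^\Delta$.

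Let $\tau$ be the character of $\Gamma=\Delta/K_1$ on $H$. It is real valued, so
\begin{equation}
b_2(M)\geq\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\tau(\gamma)^2
\geq\frac{(2g)^2}{84(g-1)}>\frac g{21}.
\end{equation}
Thus $b_2(M)$ is unbounded, and the first part of theorem \ref{thm::main} is
proved.

\subsection{Arbitrary fundamental groups}\label{subsec::groups}

Let $G$ be a finitely presented group. As in the constructions of Gompf
\cite{Gompf} and of Amor\'os, Bogomolov, Katzarkov and Pantev \cite{ABKP}, we
describe $G$ by curves on a surface. There are a closed oriented surface $F_0$ and
simple closed curves $c_1,\dots,c_l$ on it, which may meet one another, such that
\begin{equation}
G=\pi_1F_0/\langle\!\langle c_1,\dots,c_l\rangle\!\rangle.
\end{equation}
To see this, map a surface group onto $G$ and represent finitely many normal
generators of the kernel by generic immersed curves. Remove each self-intersection
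by passing one strand over a new handle, and add the two standard curves of each
new handle to the list.

We will use one copy of $\Pi$ for each curve $c_i$, and one more.

\subsubsection{The base}

\begin{lem}\label{lem::base}
There is an integral homology three-sphere $Y'$ which has a Liouville thickening
and whose fundamental group maps onto the free product of $l+1$ copies of $\Pi$.
\end{lem}
\begin{proof}
Form the connected sum $(Y_1,k)$ of $2l+2$ copies of the pair consisting of $Y$ and
a regular fiber, the fibers being oriented alternately. Then $\pi_1Y_1$ is the free
product of $2l+2$ copies of $\Pi$, and the knot $k$ represents
\begin{equation}
\zeta_1\zeta_2^{-1}\zeta_3\zeta_4^{-1}\cdots\zeta_{2l+1}\zeta_{2l+2}^{-1},
\end{equation}
where $\zeta_i$ is the copy of $\zeta$ in the $i$-th factor. Identifying the factors
in consecutive pairs maps $\pi_1Y_1$ onto the free product of $l+1$ copies of
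$\Pi$ and kills $k$. The induced surjection from the group of the exterior of $k$ is
trivial on the boundary torus.

Let $Y'$ be obtained by gluing this exterior to that of a trefoil knot in $S^3$,
exchanging meridians and longitudes. It is an integral homology sphere, and the
surjection extends to $\pi_1Y'$ by sending the trefoil group to the identity.

The manifold $Y'$ is the union along tori of the trefoil exterior, of $2l+2$ fiber
exteriors in $Y$, and of the product of a circle with a planar surface having
$2l+3$ boundary components. All these pieces are irreducible Seifert manifolds with
incompressible boundary. So $Y'$ is an irreducible graph manifold with infinite
fundamental group, and proposition \ref{prop::graph} applies.
\end{proof}

\subsubsection{The bundle}

Let $\Sigma=K\backslash\mathbf H$ be an admissible surface whose genus is at least
the number $g_0$ associated with a Liouville structure on $Y'\times[0,1]$. Let
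$D\subset\mathbf H$ be a closed disc of radius smaller than the injectivity radius
of $\Sigma$. The map $(\gamma,z)\mapsto(\gamma,K\gamma z)$ induces a fiberwise
embedding of $Y\times D$ into the bundle $\Delta\backslash(\PSL\times\Sigma)\to Y$.

Removing its interior leaves a bundle over $Y$ with trivialized boundary, whose
fiber $S$ is $\Sigma$ minus a disc. Its monodromy is a homomorphism from $\Pi$ to
the mapping class group of $S$ relative to the boundary. The induced action on
$H_1(S)=H_1(\Sigma)$ is that of $\Delta$, so
\begin{equation}\label{eq::coinv}
H_1(S)_\Pi=0.
\end{equation}

Let $F$ be obtained from $F_0$ by replacing a disc disjoint from the curves $c_i$
with $S$. Collapsing $S$ defines a surjection
\begin{equation}
\rho:\pi_1F\longrightarrow\pi_1F_0\longrightarrow G.
\end{equation}
Choose simple closed curves $x,y\subset S$ meeting transversally once. Let $c_i'$ be
a simple closed curve obtained by joining $c_i$ to $x$ with a band disjoint from
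$y$, and let $T_i$ be the Dehn twist along $c_i'$. Let $T_0$ be the identity. Fix a
base point $p$ outside $S$ and outside the supports of these twists, and set
\begin{equation}
S_i=T_i(S),\qquad i=0,\dots,l.
\end{equation}

The curves $c_i'$ lie in $R=\ker\rho$, so $\rho\circ(T_i)_*=\rho$. In particular,
$\rho$ is trivial on all loops in $S_i$. Since $y$ meets $c_i'$ exactly once, the
image in $\pi_1F_0$ of the loop $T_i(y)\subset S_i$ is conjugate to $c_i^{\pm1}$. It
follows that $R$ is normally generated by the loops in $S_0,\dots,S_l$.

Extending the monodromy on $S$ by the identity gives a homomorphism $\psi_0$ from
$\Pi$ to the pointed mapping class group $\Mod(F,p)$. It preserves $\rho$, because
$\rho$ factors through the collapse of $S$. The homomorphisms
$\psi_i=T_i\psi_0T_i^{-1}$ preserve $\rho$ as well. Together with lemma
\ref{lem::base}, the maps $\psi_0,\dots,\psi_l$ define a homomorphism
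\begin{equation}
\psi:\pi_1Y'\longrightarrow\Pi*\dots*\Pi\longrightarrow\Mod(F,p).
\end{equation}

As $F$ has genus at least two, the components of its pointed diffeomorphism group
are contractible \cite{EE}. So $\psi$ is the monodromy of an oriented $F$-bundle
$N\to Y'$ with a section. The five-manifold $N$ has a Liouville thickening by
theorem \ref{thm::bundles}. Moreover $\pi_1N=\pi_1F\rtimes\pi_1Y'$, and $\rho$
extends to a surjection $\pi_1N\to G$ with kernel
\begin{equation}
L=R\rtimes\pi_1Y'.
\end{equation}

\begin{lem}\label{lem::perfect}
The group $L$ is perfect.
\end{lem}
\begin{proof}
Let $\tilde F$ be the covering of $F$ associated with $R$. Since $H_1(Y')=0$, one
has $H_1(L)=H_1(\tilde F)_{\pi_1Y'}$, where mapping classes act through their lifts
fixing a chosen point over $p$. The preimage of each $S_i$ is a disjoint union of
copies of $S_i$. The first homology groups of all these copies generate
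$H_1(\tilde F)$, because the loops in the $S_i$ normally generate $R$.

The preimage of $F\setminus S$ is connected, since $\pi_1(F\setminus S)$ maps onto
$G$. Hence the lift of a diffeomorphism supported in $S$ is the identity on this
preimage. It therefore preserves each copy of $S$, and acts on it as the original
diffeomorphism acts on $S$.

As a consequence, the map from the first homology of any copy of $S$ to $H_1(L)$
factors through $H_1(S)_\Pi$, which vanishes by \eqref{eq::coinv}. Conjugating by
the lift of $T_i$ gives the same conclusion for the copies of $S_i$. Thus
$H_1(L)=0$.
\end{proof}

\begin{proof}[Proof of the second part of theorem \ref{thm::main}]
Let $\delta:\pi_1N\to\Delta$ be the composition of the projection to $\pi_1Y'$ with
a surjection $\pi_1Y'\to\Pi\to\Delta$. Since $L$ maps onto $\pi_1Y'$, one has
$\delta(L)=\Delta$. By lemma \ref{lem::perfect}, we can then apply lemma
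\ref{lem::step} to $N$ a total of $n-3$ times. The result is a closed
$(2n-1)$-manifold having a Liouville thickening, whose fundamental group maps onto
$G$ with perfect kernel. Proposition \ref{prop::plus} replaces it with one whose
fundamental group is $G$.
\end{proof}

\end{document}
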